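\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Hs}{\mathfrak H}
\newcommand{\A}{\mathcal A}
\newcommand{\Q}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[The reduced Bergman kernel of a Siegel domain]{The reduced Bergman kernel of a Siegel domain. Einstein metrics, homogeneity, and a conjecture of Yau}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a holomorphic map of the unit disc into the Siegel upper half space of genus $n-2$, and $D_F\subset\C^n$ the associated Siegel domain of the third kind. Decomposing the Bergman space along the characters of the real translations, we express the Bergman kernel of $D_F$ through the defining function of the domain and $\det\Im F$ alone. It follows that the Bergman metric is complete and Einstein whenever $F$ is an isometry, while for suitable isometries a cubic curvature invariant is not constant. This disproves, in every dimension $n\geq4$, Yau's conjecture that a bounded pseudoconvex domain with a complete Einstein Bergman metric is homogeneous. The counterexamples include a domain with a convex realization, and a continuum of pairwise inequivalent domains. Applied to the Laplacian, the same principle yields closed Riemannian manifolds that are not locally homogeneous, although the volume of a ball depends only on its radius. This answers a question of Kowalski and Vanhecke.
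\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper, we construct bounded pseudoconvex domains that are not homogeneous, and on which the Bergman metric nevertheless coincides with the complete K\"ahler--Einstein metric of Cheng, Mok, and Yau \cite{CY,MY}. Our approach has a parallel in Ramacher's work \cite{Ram} on the equivariant spectral function. There, the kernel of a spectral projection is split according to the irreducible representations of a symmetry group. To leading order each piece behaves like a kernel on the orbit space, and the geometry of the orbits enters through a volume factor. We apply a similar splitting to the Bergman projection, in a situation where the reduction is exact. The orbits can then be deformed without changing the volume factor. Such a deformation destroys the homogeneity of the domain, but preserves the Einstein equation.

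To describe the problem, let $D\subset\C^n$ be biholomorphic to a bounded domain, $K$ its Bergman kernel on the diagonal, and $g_{j\bar k}:=\partial_j\partial_{\bar k}\log K$ its Bergman metric. The function
\[
J:=\det(g_{j\bar k})/K
\]
is invariant under biholomorphic maps. If it is constant, then $\Ric_{j\bar k}=-\partial_j\partial_{\bar k}\log\det g=-g_{j\bar k}$. In particular, the Bergman metric of a homogeneous domain is complete and Einstein. Yau \cite[Problem 44]{Yau} raised the question of which pseudoconvex domains have an Einstein Bergman metric. The expected answer is usually quoted as \emph{Yau's conjecture}:
\begin{quote}
\emph{If the Bergman metric of a bounded pseudoconvex domain is complete and Einstein, the domain is homogeneous.}
\end{quote}
Completeness rules out trivial examples obtained by deleting an analytic set. For smoothly bounded strongly pseudoconvex domains the statement is Cheng's conjecture. It was proved by Fu and Wong \cite{FW} and Nemirovski and Shafikov \cite{NS} in dimension two, and by Huang and Xiao \cite{HX} in general. Savale and Xiao \cite{SX} proved the statement for smoothly bounded pseudoconvex domains of finite type in $\C^2$. We know of no earlier counterexample.

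Let now $\D$ be the unit disc, $\Hs_m$ the space of complex symmetric $m\times m$ matrices with positive definite imaginary part, and $n:=m+2$. For a holomorphic map $F:\D\to\Hs_m$ we put $Y:=\Im F$ and
\begin{equation}\label{eq:DF}
\begin{gathered}
\rho(z,w,u):=\Im z-(\Im w)^T\,Y(u)^{-1}\,\Im w,\\
D_F:=\{(z,w,u)\in\C\times\C^m\times\D\mid\rho(z,w,u)>0\}.
\end{gathered}
\end{equation}
This is a Siegel domain of the third kind \cite{PS}, and it is biholomorphic to a bounded, contractible, pseudoconvex domain. We compute its Bergman kernel for arbitrary $F$ in Theorem \ref{thm:kernel}. Call $F$ \emph{isometric} if
\begin{equation}\label{eq:iso}
\det Y(u)=(1-|u|^2)\,|h(u)|^2
\end{equation}
for a holomorphic function $h$ without zeros. This means that $F$ pulls back the invariant metric of $\Hs_m$ with potential $-\log\det\Im$ to the Poincar\'e metric. As our first main result, we show in Theorem \ref{thm:einstein} that for isometric $F$
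\[
K=\frac{3\,(n-1)!}{2(2\pi)^n}\,\frac1{\rho^n\,(1-|u|^2)^2\,\det Y},\qquad J\equiv\frac{2\,n^{n-1}\pi^n}{(n-1)!},
\]
and that the Bergman metric is complete. Its curvature, on the other hand, depends on the individual singular values of the differential of $F$, of which \eqref{eq:iso} fixes only the sum of squares. Mok \cite{Mok} discovered holomorphic isometries of the disc that are not totally geodesic. Using such maps, we prove in Theorem \ref{thm:main} that Yau's conjecture fails for every $n\geq4$, and that in each of these dimensions there is a continuum of pairwise inequivalent counterexamples.

The simplest one comes from Mok's square root embedding. It is the convex domain of all $(z,w_1,w_2,\sigma)\in\C^4$ with
\begin{equation}\label{eq:convex}
\Re\sigma>0,\qquad\Im\sigma>0,\qquad\rho=\Im z-\frac{(\Im w_1)^2}{\Im\sigma}-\frac{(\Im w_2)^2}{\Re\sigma}>0.
\end{equation}
Here
\[
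K=\frac{9\,|\sigma|^2}{64\pi^4\,(\Re\sigma\,\Im\sigma)^3\,\rho^4},\qquad J\equiv\frac{64\pi^4}3,
\]
and yet every automorphism preserves the function $\Re\sigma\,\Im\sigma/|\sigma|^2$.

There is a parallel problem in Riemannian geometry. Kowalski and Vanhecke \cite{KV} call a manifold \emph{ball-homogeneous} if the volume of small geodesic balls is independent of the centre. The question whether such a space is locally homogeneous goes back to their work. It has been answered affirmatively under additional curvature hypotheses, see for instance \cite{CV}. In Theorem \ref{thm:ball} we use reduced spectral functions of the Laplacian to show that the answer is negative in every dimension $\geq10$, even for closed manifolds and balls of all radii. The metrics used there are of a kind familiar from isospectral geometry \cite{Gor,Sz,Sch}. What is new is that they are ball-homogeneous.

\medskip
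In summary,
\begin{itemize}
\item\emph{equality of the Bergman and the complete K\"ahler--Einstein metric does not imply homogeneity, even for convex domains in $\C^4$;}
\item\emph{domains with this property occur in continuous families;}
\item\emph{a closed manifold on which ball volumes and the diagonal of the spectral function are the same at all points need not be locally homogeneous.}
\end{itemize}
\medskip

We finish with some comments on sources. From \cite{Ram} we take the notion of reduced kernels. Its asymptotic theorems are not needed, since the integrals that occur for $D_F$ are Gaussian. The Fourier representation of Bergman kernels of tube and Siegel domains is classical \cite{Kor,Gin}. Example \ref{ex:mok} is Mok's, and the maps in Example \ref{ex:family} are special isometries into $\Hs_2$, a domain of type IV, for which we refer to Chan and Mok \cite{CM}. We verify directly all properties of these maps that we use.

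In what follows, vectors are columns, $T$ denotes transposition, and a bar denotes entrywise conjugation. For a positive continuous weight $\varpi$ on a domain $D$, we write $A^2(D,\varpi)$ for the space of holomorphic functions that are square integrable against $\varpi$ times Lebesgue measure. By the \emph{kernel} of a Hilbert space of functions we mean its reproducing kernel on the diagonal, that is, $p\mapsto\sup\{|f(p)|^2\mid\|f\|\leq1\}$.

\section{The reduced Bergman kernel of a Siegel domain}

Let $F:\D\to\Hs_m$ be an arbitrary holomorphic map, and $D_F$ as in \eqref{eq:DF}. Write $v:=\Im w$, and for $q\in\R^m$ consider the holomorphic function
\[
\ell_q(z,w,u):=z+2q^Tw+q^TF(u)q.
\]
Completing the square gives
\begin{equation}\label{eq:square}
\Im\ell_q=\rho+(v+Yq)^TY^{-1}(v+Yq).
\end{equation}

\begin{lem}\label{lem:basic}
\leavevmode
\begin{enumerate}
\item[(a)] $D_F$ is pseudoconvex, diffeomorphic to $\R^{2n}$, and biholomorphic to a domain in the polydisc $\D^n$.
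\item[(b)] Each point $(z,w,u)\in D_F$ is mapped to $(i,0,u)$ by an automorphism of $D_F$ that preserves the coordinate $u$.
\item[(c)] Let $\chi$ be an automorphism of $\D$, $B\in\mathrm{GL}(m,\R)$, and $B'$ a real symmetric matrix. Put $\widetilde F:=B\,(F\circ\chi)\,B^T+B'$. Then $(z,w,u)\mapsto(z,Bw,\chi^{-1}(u))$ maps $D_F$ biholomorphically onto $D_{\widetilde F}$. If $F$ is isometric, so is $\widetilde F$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:square}, the continuous function $-\rho=\max_q(-\Im\ell_q)$ is plurisubharmonic on $\C^{m+1}\times\D$. Hence $D_F$ is pseudoconvex. The map $(\Re z,\log\rho,w,u)$ is a diffeomorphism onto $\R^2\times\C^m\times\D$. If $q$ runs through $0$ and the standard basis of $\R^m$, the functions $\ell_q$ together with $u$ form global holomorphic coordinates on $\C^{m+1}\times\D$. Each $\ell_q$ has positive imaginary part on $D_F$, and (a) follows by taking Cayley transforms.

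By \eqref{eq:square}, the map $(z,w,u)\mapsto(\ell_q,w+F(u)q,u)$ preserves $\rho$, and its inverse is the map belonging to $-q$. Choosing $q=-Y^{-1}v$ at the given point makes $w$ real. A real translation in $(z,w)$ and a dilation $(z,w)\mapsto(r^2z,rw)$ then give (b). Finally, (c) follows from \eqref{eq:DF} and the identity $1-|\chi(u)|^2=(1-|u|^2)|\chi'(u)|$.
\end{proof}

Write $(z,w)=x+iy$ with $x,y\in\R^{m+1}$. The group $G:=\R^{m+1}$ acts freely on $D_F$ by translation in $x$, and we identify the orbit space with $X:=D_F\cap\{x=0\}$. Fix a $G$-invariant weight
\[
\varpi:=\rho^\nu\beta(u),
\]
where $\nu\geq0$ and $\beta$ is positive and continuous on $\D$. For $\xi\in\R^{m+1}\simeq\widehat G$, let $\A_\xi$ be the space of functions $f=e^{i\xi^T(x+iy)}\varphi(u)$, with $\varphi$ holomorphic on $\D$, for which
\[
\|f\|^2:=\int_X|f|^2\,\varpi<\infty.
\]
We call the kernel $K_\xi$ of $\A_\xi$ the \emph{reduced Bergman kernel}. Further, put
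\[
W:=(\det Y)^{1/2},\qquad c(\lambda):=\frac{\Gamma(\nu+1)}{(2\lambda)^{\nu+1}}\Big(\frac\pi{2\lambda}\Big)^{m/2},
\]
and denote the kernel of $A^2(\D,\beta W)$ by $k_{\beta W}$. The next result identifies all non-trivial $\A_\xi$ with this one space, in which $F$ appears only through the volume factor $W$.

\begin{proposition}\label{prop:reduced}
Let $\lambda$ be the first component of $\xi$. If $\lambda\leq0$, then $\A_\xi=\{0\}$. If $\lambda>0$, write $\xi=(\lambda,2\lambda q)$. Then
\[
A^2(\D,\beta W)\ni\varphi\longmapsto c(\lambda)^{-1/2}e^{i\lambda\ell_q}\varphi\in\A_\xi
\]
is unitary. In particular, $K_\xi=c(\lambda)^{-1}e^{-2\lambda\Im\ell_q}\,k_{\beta W}(u)$.
\end{proposition}

\begin{proof}
We use $(\rho,v,u)\in\R_+\times\R^m\times\D$ as coordinates on $X$. The Jacobian is $1$. For $\lambda\leq0$ the integral $\int_0^\infty e^{-2\lambda\rho}\rho^\nu\,d\rho$ diverges, which gives the first assertion. For $\lambda>0$, the functions $e^{i\lambda\ell_q}$ and $e^{i\xi^T(x+iy)}$ differ by the factor $e^{i\lambda q^TF(u)q}$, which is holomorphic in $u$ and has no zeros. Thus every element of $\A_\xi$ has the form $e^{i\lambda\ell_q}\varphi(u)$ with $\varphi$ holomorphic. By \eqref{eq:square},
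\[
\int_{\R^m}\int_0^\infty|e^{i\lambda\ell_q}|^2\rho^\nu\,d\rho\,dv=\frac{\Gamma(\nu+1)}{(2\lambda)^{\nu+1}}\int_{\R^m}e^{-2\lambda v^TY^{-1}v}\,dv=c(\lambda)W(u),
\]
and the proposition follows.
\end{proof}

Integrating over the characters, we obtain

\begin{thm}[\bf Reduction formula for the Bergman kernel]\label{thm:kernel}
The kernel of $A^2(D_F,\varpi)$ equals
\[
\frac1{(2\pi)^{n-1}}\int_{\R^{m+1}}K_\xi\,d\xi=\frac{\Gamma(n+\nu)}{2(2\pi)^{n-1}\Gamma(\nu+1)}\;\frac{k_{\beta W}(u)}{W(u)\,\rho^{\,n+\nu}}.
\]
\end{thm}

\begin{proof}
The normalized Fourier transform in $x$ is a unitary map $f\mapsto\hat f$ from $L^2(D_F,\varpi)$ onto $L^2(\R^{m+1};L^2(X,\varpi))$. It turns the Cauchy--Riemann equations, understood in the sense of distributions, into
\begin{equation}\label{eq:CR}
(\partial_{y_j}+\xi_j)\hat f=0\quad(1\leq j\leq m+1),\qquad\partial_{\bar u}\hat f=0.
\end{equation}
No derivatives in $\xi$ occur. Test against products $\psi_1(\xi)\psi_2(y,u)$, with $\psi_2$ in a countable dense subset of $C_c^\infty(X)$. This shows that \eqref{eq:CR} holds if and only if it holds on $X$ for almost every $\xi$.

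For fixed $\xi$, the system says that $e^{\xi^Ty}\hat f$ is locally a holomorphic function of $u$ alone. The slices $\{u=\mathrm{const}\}$ of $X$ are connected, so it is globally such a function. Hence $f$ is holomorphic if and only if $\hat f(\xi)$ is the restriction to $X$ of an element of $\A_\xi$ for almost every $\xi$.

By Proposition \ref{prop:reduced}, we therefore have a unitary map from $L^2\big(\{\lambda>0\};A^2(\D,\beta W)\big)$ onto $A^2(D_F,\varpi)$. On the dense set of families $(\varphi_\xi)$ with compact support in $\{\lambda>0\}$, it is given pointwise by the absolutely convergent integral
\[
f(z,w,u)=(2\pi)^{-(n-1)/2}\int c(\lambda)^{-1/2}e^{i\lambda\ell_q(z,w,u)}\varphi_\xi(u)\,d\xi.
\]
Consequently, the squared norm of the evaluation at $(z,w,u)$ is $(2\pi)^{1-n}\int K_\xi\,d\xi$. Now $d\xi=(2\lambda)^m\,d\lambda\,dq$, and \eqref{eq:square} gives
\[
\int_{\R^m}e^{-2\lambda\Im\ell_q}\,dq=e^{-2\lambda\rho}\Big(\frac\pi{2\lambda}\Big)^{m/2}W^{-1}.
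\]
Thus
\[
\int K_\xi\,d\xi=\frac{k_{\beta W}}{\Gamma(\nu+1)\,W}\int_0^\infty(2\lambda)^{n+\nu-1}e^{-2\lambda\rho}\,d\lambda=\frac{\Gamma(n+\nu)\,k_{\beta W}}{2\,\Gamma(\nu+1)\,W\rho^{\,n+\nu}}.\qedhere
\]
\end{proof}

\section{The Einstein equation for the Bergman metric}

From now on $F$ is isometric, and we put
\[
\Psi:=\rho^n\,(1-|u|^2)^2\,\det Y.
\]

\begin{thm}[\bf Bergman--Einstein metrics from holomorphic isometries]\label{thm:einstein}
Let $F:\D\to\Hs_m$ satisfy \eqref{eq:iso}. For every $s\geq0$, the kernel of $A^2(D_F,\Psi^s)$ is
\begin{equation}\label{eq:Ks}
\frac{3(2s+1)\,\Gamma(n+ns)}{2(2\pi)^n\,\Gamma(1+ns)}\;\Psi^{-1-s}.
\end{equation}
The Bergman metric $g$ of $D_F$ is complete, and $J\equiv2n^{n-1}\pi^n/(n-1)!$. In particular, $\Ric=-g$.
\end{thm}

\begin{proof}
We apply Theorem \ref{thm:kernel} with $\nu=ns$ and $\beta=(1-|u|^2)^{2s}(\det Y)^s$. By \eqref{eq:iso},
\[
\beta W=(1-|u|^2)^{a}\,|h^{s+1/2}|^2,\qquad a:=3s+\tfrac12,
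\]
where the power of $h$ is defined because $h$ has no zeros on $\D$. The kernel of $A^2(\D,(1-|u|^2)^a)$ is $\frac{a+1}\pi(1-|u|^2)^{-a-2}$. Multiplying a weight by $|H|^2$, with $H$ holomorphic and zero-free, divides the kernel by $|H|^2$. Hence
\[
k_{\beta W}=\frac{3(2s+1)}{2\pi}\,\frac1{(1-|u|^2)^2\,\beta W},
\]
and \eqref{eq:Ks} follows.

Take $s=0$. Up to a pluriharmonic function, $\log K$ equals
\begin{equation}\label{eq:potential}
-n\log\rho-3\log(1-|u|^2).
\end{equation}
Furthermore,
\begin{equation}\label{eq:split}
v^TY^{-1}v=\tfrac12\,\bar w^TY^{-1}w-\tfrac12\Re\big(w^TY^{-1}w\big).
\end{equation}
At a point with $w=0$ the Bergman metric is therefore
\begin{equation}\label{eq:metric}
g=\frac{n\,|dz|^2}{4\rho^2}+\frac{n\,d\bar w^T\,Y^{-1}dw}{2\rho}+\frac{3\,|du|^2}{(1-|u|^2)^2}.
\end{equation}
Its determinant is $3\,n^{n-1}2^{-n}\Psi^{-1}$, and division by \eqref{eq:Ks} gives the stated value of $J$ at these points. Since $J$ is invariant under automorphisms, Lemma \ref{lem:basic} (b) shows that it has this value everywhere.

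By \eqref{eq:metric} and Lemma \ref{lem:basic} (b), we have $g\geq3|du|^2/(1-|u|^2)^2$ on all of $D_F$. The $u$-coordinates of a Cauchy sequence thus stay in a compact set $\Sigma\subset\D$. Choose $\eps>0$ such that the closed $\eps$-balls about the points $(i,0,u)$, $u\in\Sigma$, are compact. By Lemma \ref{lem:basic} (b), the same is true at every point lying over $\Sigma$. Hence the sequence converges, and $g$ is complete.
\end{proof}

We shall use two kinds of isometric maps $F_0:\D\to\Hs_2$. Each of them gives, for every $m\geq2$, the isometric block diagonal map
\begin{equation}\label{eq:block}
F:=F_0\oplus i\,1_{m-2}:\D\longrightarrow\Hs_m.
\end{equation}

\begin{ex}\label{ex:mok}
Let $\sigma(u):=\sqrt{i(1+u)/(1-u)}$, which maps $\D$ biholomorphically onto the open first quadrant. Following \cite{Mok}, put $F_0:=\mathrm{diag}(\sigma,i\sigma)$. Then
\[
\det\Im F_0=\Im\sigma\,\Re\sigma=\tfrac12\Im(\sigma^2)=\frac{1-|u|^2}{2\,|1-u|^2},
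\]
so $F_0$ is isometric. With $\sigma$ as a coordinate in place of $u$, the domain $D_F$ is given by
\[
\Re\sigma>0,\qquad\Im\sigma>0,\qquad\Im z>\frac{v_1^2}{\Im\sigma}+\frac{v_2^2}{\Re\sigma}+v_3^2+\dots+v_m^2.
\]
It is convex, because $(a,b)\mapsto a^2/b$ is convex for $b>0$. We also note that
\begin{equation}\label{eq:sigma}
(1-|u|^2)\,|\sigma'(u)|=\frac{2\Re\sigma\,\Im\sigma}{|\sigma|}.
\end{equation}
For $m=2$ we obtain the domain \eqref{eq:convex}, and \eqref{eq:Ks} and \eqref{eq:sigma} give the kernel stated there.
\end{ex}

\begin{ex}\label{ex:family}
For $b>0$ put $\tau:=1+ib$. The function $i(\tau-u^2)$ has imaginary part $1-\Re(u^2)>0$ on $\D$. Let $\varsigma(u)$ be its square root in the first quadrant, and set
\[
F_0:=\begin{pmatrix}\varsigma&u\\u&i\varsigma\end{pmatrix}.
\]
Then $\Im\varsigma>0$ and
\[
\det\Im F_0=\tfrac12\big(1-\Re(u^2)\big)-(\Im u)^2=\tfrac12(1-|u|^2).
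\]
Thus $F_0$ takes values in $\Hs_2$ and is isometric. From $\varsigma'=-iu/\varsigma$ we get
\begin{equation}\label{eq:detF}
\det F_0'=i(\varsigma')^2-1=-\frac1{1-u^2/\tau}.
\end{equation}
We denote the domain belonging to \eqref{eq:block} by $D_b^n$.
\end{ex}

\section{The curvature operator. Non-homogeneity and moduli}

Let $\Q$ be the curvature operator of the Bergman metric on the symmetric square of the holomorphic tangent space, normalized as in Appendix \ref{appendix}. Its eigenvalues are biholomorphic invariants. We now compute them at an arbitrary point of $D_F$, where $F$ is isometric and $m\geq2$. By Lemma \ref{lem:basic} (b) and (c), we may assume that the point is $(i,0,0)$ and that $F(0)=i\,1_m$. Writing $1$ for the identity matrix, put
\[
S(u):=(F(u)-i)(F(u)+i)^{-1}=Au+Cu^2+O(u^3).
\]
The matrices $S,A,C$ are symmetric, $A=F'(0)/2i$, and
\begin{equation}\label{eq:Y}
Y=(1-S)^{-1}(1-S\bar S)(1-\bar S)^{-1}.
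\end{equation}

\begin{lem}\label{lem:AC}
We have $\tr A\bar A=1$, $\tr C\bar A=0$, and
\[
\delta:=\tr C\bar C=\tfrac12\big(1-\tr((A\bar A)^2)\big).
\]
\end{lem}

\begin{proof}
By \eqref{eq:iso} and \eqref{eq:Y}, the function $\log\det(1-S\bar S)-\log(1-|u|^2)$ is harmonic. Since $S(0)=0$, every term of its Taylor series at $0$ is divisible by $u\bar u$. Hence it vanishes, that is,
\[
\tr S\bar S+\tfrac12\tr((S\bar S)^2)+\dots=|u|^2+\tfrac12|u|^4+\cdots.
\]
Now compare the coefficients of $u\bar u$, $u^2\bar u$, and $u^2\bar u^2$.
\end{proof}

\begin{proposition}\label{prop:curv}
At the point considered, $6\Q$ is unitarily equivalent to the direct sum of the matrices
\begin{equation}\label{eq:blocks}
A\bar A,\qquad
\begin{pmatrix}1&\sqrt\delta\\\sqrt\delta&\frac3n\end{pmatrix},\qquad
\begin{pmatrix}0&-\sqrt{\frac3{2n}}\\-\sqrt{\frac3{2n}}&\frac3n-\frac12\end{pmatrix},
\end{equation}
and of $3/n$ times an identity matrix whose size depends only on $n$.
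\end{proposition}

\begin{proof}
Introduce holomorphic coordinates $(t,\zeta,u)\in\C\times\C^m\times\C$, centred at $(i,0,0)$, by
\[
\frac{1+t}{1-t}=-iz+\tfrac12\,w^T(1-S)w,\qquad\zeta=\frac{1-t}{\sqrt2}\,(1-S)w.
\]
From \eqref{eq:Y} and the identity $1-\bar S=(1-S\bar S)-(1-S)\bar S$ we obtain
\begin{align*}
\tfrac12\,\bar w^TY^{-1}w&=|1-t|^{-2}\,\bar\zeta^T(1-S\bar S)^{-1}\zeta,\\
\tfrac12\,w^TY^{-1}w&=\tfrac12\,w^T(1-S)w-(1-t)^{-2}\,\zeta^T\bar S(1-S\bar S)^{-1}\zeta.
\end{align*}
With \eqref{eq:split} this gives $|1-t|^2\rho=1-E$, where
\[
E:=|t|^2+\bar\zeta^T(1-S\bar S)^{-1}\zeta+\Re\Big(\frac{1-\bar t}{1-t}\;\zeta^T\bar S(1-S\bar S)^{-1}\zeta\Big).
\]
By \eqref{eq:potential}, the function $\phi:=-n\log(1-E)-3\log(1-|u|^2)$ is a potential for $g$. Put $\alpha:=\zeta^T\bar A\zeta$ and $\gamma:=\zeta^T\bar C\zeta$. Modulo terms of order at least five,
\begin{align*}
-\log(1-E)={}&|t|^2+|\zeta|^2+\Re(\bar u\alpha)+\tfrac12(|t|^2+|\zeta|^2)^2\\
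&+|u|^2|\bar A\zeta|^2+\Re(\bar u^2\gamma)+\Re\big((t-\bar t)\,\bar u\alpha\big).
\end{align*}
The parts of $\phi$ of bidegree $(1,1)$, $(2,1)$, and $(2,2)$ are therefore
\begin{align*}
\phi_{1,1}&=n(|t|^2+|\zeta|^2)+3|u|^2,\qquad\phi_{2,1}=\tfrac n2\,\bar u\alpha,\\
\phi_{2,2}&=\tfrac n2(|t|^2+|\zeta|^2)^2+\tfrac32|u|^4+n|u|^2|\bar A\zeta|^2+n\Re(\bar u^2\gamma-\bar t\bar u\alpha).
\end{align*}
By Lemma \ref{lem:app}, the quartic form of $\Q$ is $\phi_{2,2}-\frac{n^2}{12}|\alpha|^2$. We pass to orthonormal coordinates by substituting $t/\sqrt n$, $\zeta/\sqrt n$, $u/\sqrt3$ for $t,\zeta,u$. The quartic form of $6\Q$ becomes
\begin{equation}\label{eq:6Q}
\begin{split}
\tfrac3n(|t|^2+|\zeta|^2)^2+|u|^4&+2|u|^2|\bar A\zeta|^2+2\Re(\bar u^2\gamma)\\
&-2\sqrt{\tfrac3n}\,\Re(\bar t\bar u\alpha)-\tfrac12|\alpha|^2.
\end{split}
\end{equation}

By Lemma \ref{lem:AC}, the symmetric $m\times m$ matrices have a basis $M_1,M_2,\dots$ that is orthonormal for the product $\tr M\bar M'$, with $M_1=A$ and $\sqrt\delta\,M_2=C$. Put $\alpha_j:=\zeta^T\bar M_j\zeta$. Then
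\[
\alpha=\alpha_1,\qquad\gamma=\sqrt\delta\,\alpha_2,\qquad|\zeta|^4=\sum_j|\alpha_j|^2,
\]
and the quadratic forms $t^2$, $u^2$, $\sqrt2\,tu$, $\sqrt2\,t\zeta_k$, $\sqrt2\,u\zeta_k$, $\alpha_j$ are orthonormal linear coordinates on the symmetric square. In these coordinates, \eqref{eq:6Q} is given by the three matrices \eqref{eq:blocks} on
\[
(\sqrt2\,u\zeta_k)_{1\leq k\leq m},\qquad(u^2,\alpha_2),\qquad(\sqrt2\,tu,\alpha_1),
\]
respectively, and by $3/n$ on each of the remaining coordinates.
\end{proof}

We can now prove the principal result of this paper.

\begin{thm}[\bf Counterexamples to Yau's conjecture]\label{thm:main}
Let $n\geq4$. Each of the domains in $\C^n$ given by Examples \ref{ex:mok} and \ref{ex:family} is biholomorphic to a bounded, contractible, pseudoconvex domain, has a complete Einstein Bergman metric, and is not homogeneous. The domain of Example \ref{ex:mok} has a convex realization. The domains $D_b^n$, $b>0$, are pairwise not biholomorphic.
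\end{thm}

\begin{proof}
By Lemma \ref{lem:basic} (a), Theorem \ref{thm:einstein}, and Example \ref{ex:mok}, only the non-homogeneity and the last assertion remain to be shown.

Let $F$ be as in \eqref{eq:block}, and consider a point lying over $u\in\D$. To normalize it, apply Lemma \ref{lem:basic} (c) with $\chi(0)=u$, $\chi'(0)=1-|u|^2$, $B=Y(u)^{-1/2}$, and $B'=-B\Re F(u)B$. This yields
\[
A=\frac{1-|u|^2}{2i}\,Y(u)^{-1/2}F'(u)\,Y(u)^{-1/2}.
\]
The matrix $A$ vanishes outside its upper left $2\times2$ block. Let $a_1,a_2$ be the eigenvalues of the corresponding block of $A\bar A$. By Lemma \ref{lem:AC} we have $a_1+a_2=1$ and $\delta=a_1a_2$. Hence $\tr((A\bar A)^3)=1-3\delta$ and
\begin{equation}\label{eq:delta}
\sqrt\delta=\frac{(1-|u|^2)^2\,|\det F_0'(u)|}{4\det\Im F_0(u)}.
\end{equation}
The cube of the second matrix in \eqref{eq:blocks} has trace $1+(3/n)^3+3\delta(1+3/n)$. Proposition \ref{prop:curv} therefore gives
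\[
\tr\big((6\Q)^3\big)=c_n+\frac{9\delta}n,
\]
with a constant $c_n$ depending only on $n$. Consequently, every biholomorphic map between two of our domains preserves the function $\delta$. By \eqref{eq:sigma}, \eqref{eq:detF}, and \eqref{eq:delta},
\[
\sqrt\delta=\frac{\Re\sigma\,\Im\sigma}{|\sigma|^2}\quad\text{in Example \ref{ex:mok}},\qquad
\sqrt\delta=\frac{1-|u|^2}{2\,|1-u^2/\tau|}\quad\text{in Example \ref{ex:family}}.
\]
Neither function is constant, so none of the domains is homogeneous.

Finally, let $\Phi:D_b^n\to D_{b'}^n$ be biholomorphic, and $\tau':=1+ib'$. On both domains,
\[
\partial\bar\partial\log\delta=2\,\partial\bar\partial\log(1-|u|^2).
\]
The null spaces of this form are the tangent spaces to the fibres of $u$, and these fibres are connected. Thus $\Phi$ and $\Phi^{-1}$ map fibres to fibres, and $\Phi$ induces an automorphism of $\D$ compatible with $\delta$. Since $|\tau|,|\tau'|>1$, on either domain $\delta$ attains its maximum exactly at $u=0$. The induced automorphism is therefore a rotation $u\mapsto e^{i\vartheta}u$, and $|1-e^{2i\vartheta}u^2/\tau'|=|1-u^2/\tau|$ on $\D$. This forces $|\tau|=|\tau'|$, that is, $b=b'$.
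\end{proof}

\begin{rem}
The invariant $\delta$ is local, so these K\"ahler metrics are not even locally homogeneous. On the other hand, by \eqref{eq:Ks} the kernel of $A^2(D_F,K^{-s})$ is a constant multiple of $K^{1+s}$ for every $s\geq0$, exactly as on a homogeneous domain. Adding this whole family of identities to the hypotheses would therefore not repair the conjecture.
\end{rem}

\section{The compact case. Ball-homogeneous spaces}

We now turn to the original setting of \cite{Ram}, a compact group acting on a closed Riemannian manifold. Again, each reduced kernel has more symmetry than the space itself.

Identify $\R^8$ with the pairs of quaternions, let $\mathbf i_1,\mathbf i_2,\mathbf i_3$ be the standard imaginary units, and put $I_a(x_1,x_2):=(\mathbf i_ax_1,-\mathbf i_ax_2)$. The $I_a$ are anticommuting orthogonal complex structures. Hence $x,I_1x,I_2x,I_3x$ are orthonormal for each $x\in S^7$. Define $1$-forms on $S^7$ by $\theta_a(V):=\langle I_ax,V\rangle$, $V\in T_xS^7$.

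Let $L$ be a compact connected Lie group of rank at least $3$, with a bi-invariant metric scaled so that its Ricci curvature is at most $2$. Let $G\subset L$ be a $3$-dimensional torus, and $E_1,E_2,E_3$ an orthonormal basis of its Lie algebra, regarded as left-invariant vector fields on $L$. For $0<\eps\leq1/2$ we equip $M:=S^7\times L$ with the metric
\begin{equation}\label{eq:KK}
|(V,U)|^2:=|V|^2+\Big|U+\eps\sum_a\theta_a(V)E_a\Big|^2.
\end{equation}
For $L=G$ these are among the manifolds that Szab\'o \cite{Sz} showed to be isospectral to homogeneous ones without being locally homogeneous. The use of torus characters in this context goes back to Gordon \cite{Gor}, and the passage from $G$ to $L$ to Schueth \cite{Sch}. Let $e(p,\cdot\,,\mu)$ be the spectral function of the Laplacian of $M$, and $d$ the Riemannian distance.

\begin{thm}[\bf Ball-homogeneity without local homogeneity]\label{thm:ball}
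For any $p,p'\in M$ there is a volume-preserving diffeomorphism $\Theta$ of $M$ with $\Theta(p)=p'$ such that
\begin{equation}\label{eq:Theta}
e(p',\Theta(\cdot),\mu)=e(p,\cdot\,,\mu)\quad\text{for all }\mu,\qquad d(p',\Theta(\cdot))=d(p,\cdot).
\end{equation}
In particular, $e(p,p,\mu)$ and the volume of the ball of any given radius about $p$ are independent of $p$. Nevertheless, $M$ is not locally homogeneous.
\end{thm}

\begin{proof}
The volume density of \eqref{eq:KK} is the product density, and
\[
|df|^2=\Big|d_{S^7}f-\eps\sum_a(E_af)\,\theta_a\Big|^2+|d_Lf|^2.
\]
The torus $G$ acts isometrically on $M$ by right translation. Its isotypic components are the spaces $L^2(S^7)\otimes L^2_Z(L)$, where $Z$ runs through a lattice in $\R^3$ and $E_a$ acts on $L^2_Z(L)$ as $iZ_a$. On such a component the Laplacian is $P_Z\otimes1+1\otimes P_L$. Here $P_L$ is the Laplacian of $L$, and $P_Z$ is the operator with quadratic form $\int_{S^7}|df-i\eps f\sum_aZ_a\theta_a|^2$. The reduced spectral function is therefore a finite sum
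\[
e_Z\big((x,l),(y,k),\mu\big)=\sum_{\mu_1+\mu_2\leq\mu}\Pi^Z_{\mu_1}(x,y)\;\widetilde\Pi^Z_{\mu_2}(l^{-1}k),
\]
where $\Pi^Z$ and $\widetilde\Pi^Z$ are the Schwartz kernels of the eigenprojections of $P_Z$ and of $P_L|_{L^2_Z(L)}$.

The operator $P_Z$ commutes with all orthogonal maps that commute with $I_Z:=\sum_aZ_aI_a$. For $Z\neq0$ these form the unitary group of the complex structure $I_Z/|Z|$, which is transitive on pairs of unit vectors with a given Hermitian product. Hence $\Pi^Z_{\mu_1}(x,y)$ depends only on $\langle x,y\rangle$ and $\langle I_Zx,y\rangle$. This is also true for $Z=0$.

Let $p=(x,l)$ and $p'=(x',l')$. Choose $R\in\mathrm O(8)$ with $Rx=x'$ and $RI_ax=I_ax'$ for $a=1,2,3$, and put $\Theta(y,k):=(Ry,l'l^{-1}k)$. Then $\Theta$ preserves volume and maps $p$ to $p'$. Moreover,
\[
\langle x',Ry\rangle=\langle x,y\rangle,\qquad\langle I_Zx',Ry\rangle=\langle I_Zx,y\rangle
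\]
for all $Z$ simultaneously. Summing the $e_Z$ over $Z$ gives the first identity in \eqref{eq:Theta}. The same identity then holds for the heat kernel $H_t$. The second identity follows from Varadhan's formula $d^2=-\lim_{t\to0}4t\log H_t$, which is valid for all pairs of points of a closed connected manifold \cite[Chapter 5]{Hsu}.

It remains to exclude local homogeneity. The metric \eqref{eq:KK} is a connection metric over $S^7$ with totally geodesic fibres. The connection takes values in an abelian algebra, and its curvature is
\[
\Omega(V,V')=\eps\sum_ad\theta_a(V,V')E_a=2\eps\sum_a\langle I_aV,V'\rangle E_a.
\]
Let $\widetilde V$ be the horizontal lift of $V$, $U$ a vertical vector, and $\{V_j\}$ an orthonormal basis of $T_xS^7$. Each $\theta_a$ is dual to a Killing field, so $d^*d\theta_a=12\,\theta_a$. O'Neill's formulae \cite[Proposition 9.36]{Besse} give
\begin{align*}
\Ric(\widetilde V,\widetilde V)&=6|V|^2-\tfrac12\sum_j|\Omega(V,V_j)|^2=(6-6\eps^2)|V|^2+2\eps^2\sum_a\theta_a(V)^2,\\
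\Ric(\widetilde V,U)&=\tfrac12\langle d^*\Omega(V),U\rangle=6\eps\sum_a\theta_a(V)\langle E_a,U\rangle,\\
\Ric(U,U)&=\Ric_L(U,U)+\tfrac14\sum_{j,k}\langle\Omega(V_j,V_k),U\rangle^2\leq(2+6\eps^2)|U|^2.
\end{align*}
Let $\mathcal D\subset TS^7$ be spanned by the fields $I_ax$, and let $\mathcal E\subset TM$ be its preimage. Consider the form $\Ric-(6-6\eps^2)\langle\cdot,\cdot\rangle$. Its null space contains $\mathcal E^\perp$. It is positive definite on the horizontal lift of $\mathcal D$ and, since $\eps\leq1/2$, negative definite on the vertical space. So it is non-degenerate on $\mathcal E$, and its null space is exactly $\mathcal E^\perp$.

Every local isometry thus preserves $\mathcal E$, and hence the zero set of the bracket tensor $\Lambda^2\mathcal E\to TM/\mathcal E$. This tensor vanishes over $x$ if and only if $I_aI_bx\in\mathcal D_x$ for all $a\neq b$. At $x=(1,0)$ that is the case. At $x=(1,1)/\sqrt2$, the vector $I_1I_2x=(\mathbf i_3,\mathbf i_3)/\sqrt2$ is orthogonal to $\mathcal D_x$. Therefore $M$ is not locally homogeneous.
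\end{proof}

Taking for $L$ a torus gives examples in every dimension $\geq10$. The choice $L=\mathrm{SU}(2)^3$ gives a simply connected one.

\section{Sharpness}

We end by describing the limits of the construction. For $m=1$, condition \eqref{eq:iso} and the Schwarz--Pick lemma force $F$ to be a biholomorphism onto the upper half plane. The map
\[
(z,w,u)\longmapsto\begin{pmatrix}F(u)&w\\w&z\end{pmatrix}
\]
then identifies $D_F$ with the symmetric domain $\Hs_2$. Thus $n=4$ is the lowest dimension that our method reaches, and we do not decide Yau's conjecture for $n=2,3$.

Nor do we decide it for domains with smooth boundary. The boundary hypersurface $\{\rho=0\}$ of $D_F$ is swept out by analytic discs, namely the images of $\{z=0,\,w=0\}$ under the maps in the proof of Lemma \ref{lem:basic} (b). Theorem \ref{thm:main} shows that boundary hypotheses such as those in \cite{HX} cannot be replaced by completeness, contractibility, or the existence of a convex realization.

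Finally, a ball-homogeneous surface has constant curvature, since the curvature appears in the expansion of the area of small discs. Theorem \ref{thm:ball} does not decide the question of Kowalski and Vanhecke in dimensions $3$ to $9$.

\appendix

\section{Curvature and K\"ahler potentials}\label{appendix}

Let $g_{j\bar k}=\partial_j\partial_{\bar k}\phi$ be a K\"ahler metric near $0\in\C^n$. Its curvature tensor is
\begin{equation}\label{eq:R}
R_{i\bar jk\bar l}=-\phi_{i\bar jk\bar l}+\sum_{p,q}g^{p\bar q}\,\phi_{ik\bar q}\,\phi_{p\bar j\bar l}.
\end{equation}
It is symmetric in $i,k$ and in $j,l$. It therefore defines a Hermitian operator $\Q$ on the symmetric square of the holomorphic tangent space, determined by its \emph{quartic form}
\[
\langle\Q(x\otimes x),x\otimes x\rangle=-\tfrac14\sum R_{i\bar jk\bar l}\,x_i\bar x_jx_k\bar x_l.
\]
Here the inner product is normalized by $|x\otimes x|=|x|^2$. Holomorphic isometries intertwine these operators. Let $\phi_{r,s}$ be the part of the Taylor series of $\phi$ at $0$ of degree $r$ in $x$ and degree $s$ in $\bar x$.

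\begin{lem}\label{lem:app}
If $\phi_{1,1}=\sum_jg_j|x_j|^2$ and $\phi_{2,1}=\sum_j\bar x_j\,p_j(x)$, then the quartic form of $\Q$ at $0$ is $\phi_{2,2}-\sum_j|p_j|^2/g_j$.
\end{lem}

\begin{proof}
By Taylor's formula, $\phi_{2,2}=\frac14\sum\phi_{i\bar jk\bar l}(0)\,x_i\bar x_jx_k\bar x_l$ and $p_j=\frac12\sum\phi_{ik\bar j}(0)\,x_ix_k$. Insert this into \eqref{eq:R}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Besse} A.~L. Besse, \emph{Einstein manifolds}, Springer, Berlin, 1987.

\bibitem{CV} G.~Calvaruso and L.~Vanhecke, \emph{Special ball-homogeneous spaces}, Z. Anal. Anwendungen \textbf{16} (1997), 789--800.

\bibitem{CM} S.~T. Chan and N.~Mok, \emph{Holomorphic isometries of $\mathbb B^m$ into bounded symmetric domains arising from linear sections of minimal embeddings of their compact duals}, Math. Z. \textbf{286} (2017), 679--700.

\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. \textbf{33} (1980), 507--544.

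\bibitem{FW} S.~Fu and B.~Wong, \emph{On strictly pseudoconvex domains with K\"ahler--Einstein Bergman metrics}, Math. Res. Lett. \textbf{4} (1997), 697--703.

\bibitem{Gin} S.~G. Gindikin, \emph{Analysis in homogeneous domains}, Russian Math. Surveys \textbf{19} (1964), no.~4, 1--89.

\bibitem{Gor} C.~S. Gordon, \emph{Isospectral closed Riemannian manifolds which are not locally isometric. II}, Contemp. Math. \textbf{173} (1994), 121--131.

\bibitem{Hsu} E.~P. Hsu, \emph{Stochastic analysis on manifolds}, Grad. Stud. Math., vol.~38, Amer. Math. Soc., 2002.

\bibitem{HX} X.~Huang and M.~Xiao, \emph{Bergman--Einstein metrics, a generalization of Kerner's theorem and Stein spaces with spherical boundaries}, J. reine angew. Math. \textbf{770} (2021), 183--203.

\bibitem{Kor} A.~Kor\'anyi, \emph{The Bergman kernel function for tubes over convex cones}, Pacific J. Math. \textbf{12} (1962), 1355--1359.

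\bibitem{KV} O.~Kowalski and L.~Vanhecke, \emph{Ball-homogeneous and disk-homogeneous Riemannian manifolds}, Math. Z. \textbf{180} (1982), 429--444.

\bibitem{Mok} N.~Mok, \emph{Extension of germs of holomorphic isometries up to normalizing constants with respect to the Bergman metric}, J. Eur. Math. Soc. \textbf{14} (2012), 1617--1656.

\bibitem{MY} N.~Mok and S.-T. Yau, \emph{Completeness of the K\"ahler--Einstein metric on bounded domains and the characterization of domains of holomorphy by curvature conditions}, Proc. Sympos. Pure Math. \textbf{39}, Part 1 (1983), 41--59.

\bibitem{NS} S.~Nemirovski and R.~Shafikov, \emph{Conjectures of Cheng and Ramadanov}, Russian Math. Surveys \textbf{61} (2006), 780--782.

\bibitem{PS} I.~I. Piatetski-Shapiro, \emph{Automorphic functions and the geometry of classical domains}, Gordon and Breach, New York, 1969.

\bibitem{Ram} P.~Ramacher, \emph{The equivariant spectral function of an invariant elliptic operator. $L^p$-bounds, caustics, and concentration of eigenfunctions}, arXiv:1512.02193.

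\bibitem{SX} N.~Savale and M.~Xiao, \emph{K\"ahler--Einstein Bergman metrics on pseudoconvex domains of dimension two}, Duke Math. J. \textbf{174} (2025).

\bibitem{Sch} D.~Schueth, \emph{Continuous families of isospectral metrics on simply connected manifolds}, Ann. of Math. (2) \textbf{149} (1999), 287--308.

\bibitem{Sz} Z.~I. Szab\'o, \emph{Locally non-isometric yet super isospectral spaces}, Geom. Funct. Anal. \textbf{9} (1999), 185--214.

\bibitem{Yau} S.-T. Yau, \emph{Problem section}, Seminar on Differential Geometry, Ann. of Math. Stud., vol.~102, Princeton Univ. Press, 1982, pp.~669--706.

\end{thebibliography}

\end{document}
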